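\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{cor}{Corollary}
\def\ve{\varepsilon}
\def\E{\mathbb E}
\def\Z{\mathbb Z}

\begin{document}

\title[Almost primes and bounded depth circuits]
{Almost primes in bounded depth circuits and the cost of predicting the Moebius function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $k\geq 2$, we obtain an asymptotic formula for the number of products of $k$ primes
accepted by an arbitrary bounded depth circuit of subexponential size with counting gates to a
prime modulus. We also show that every Boolean function that correlates with the Moebius function
computes Majority in bounded depth. Hence Moebius randomness holds for $ACC^0$, unless $ACC^0$
computes Majority for infinitely many input lengths. Both results come from embedding a counting
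problem in type-II sums.
\end{abstract}
\maketitle

\noindent{\bf \S0. Introduction}

Let $X=2^\lambda$ with $\lambda$ large. We view $f:\{0,\dots,X-1\}\to\{0,1\}$ as a function of
$\lambda$ binary digits and extend it by zero to $\Z$. Questions of Sarnak and Kalai ask how much
of the multiplicative structure of $x$ can be detected by an $f$ of low complexity; see [K-K-V].
Green [Gr] showed that the Moebius function $\mu$ is orthogonal to bounded depth circuits.
Bourgain [B], extending work of Mauduit and Rivat [M-R], treated all Walsh functions, that is,
a single parity gate. These arguments rely on the Fourier-Walsh spectrum, which may be flat
already for a quadratic polynomial in the digits.

An $AC^0[r]$ circuit has NOT gates and unbounded fan-in AND, OR and $\mathrm{MOD}_r$ gates.
No uniformity is assumed. Let $E_k$ be the set of $x<X$ that are products of $k$ distinct primes.
We write $p\sim P$ for a prime in $(P,2P]$.

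\begin{thm}
Fix a prime $\ell$ and integers $\Delta\geq1$, $k\geq2$. Let $f$ be computed by an $AC^0[\ell]$
circuit of depth $\Delta$ and size at most $2^s$, where $s\geq\log_2\lambda$. Let $\rho$ be the
mean of $f$ over the integers in $[0,X)$ coprime to $2\ell$. Then
$$
\frac1{|E_k|}\sum_{x\in E_k}f(x)=\rho+O\Big(\frac{\log s}{\log\lambda}\Big).\eqno{(0.1)}
$$
Moreover, there is $C=C(\ell,\Delta)$ such that for $2^{s^C}\leq P\leq2^{\lambda/s^C}$
$$
\sum_{p\sim P}\Big|\sum_{q\ \mathrm{prime}}f(pq)\log q-\rho\frac Xp\Big|\ll\frac X{s\log P}.
\eqno{(0.2)}
$$
The implied constants depend only on $\ell,\Delta,k$.
\end{thm}

The error in (0.1) tends to zero for circuits of size $\exp(\lambda^{o(1)})$. This covers the
zero set of any polynomial over $\mathbb F_\ell$ of degree $\lambda^{o(1)}$ in the digits.
In particular such circuits cannot tell products of two primes from products of three, the
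distinction that sieve methods miss. Since $E_k$ has density $\lambda^{-1+o(1)}$, this does not
follow from orthogonality to $\mu$. Estimate (0.2) is a prime number theorem for almost all
dilates $f(p\,\cdot)$. We do not reach $k=1$, because our type-II range ends at
$P=2^{\lambda/s^C}$.

For general composite $r$ the necessary circuit lower bounds are unknown. The next result shows
that a lower bound for Majority is all that is needed for Moebius randomness. It applies to any
multiplicative $g:\mathbb N\to[-1,1]$, possibly depending on $\lambda$, such that
$$
\Big|\sum_{n\leq Y}g(n)\chi(n)\Big|\leq\frac Y\lambda\qquad(X^{1/2}\leq Y\leq3X)\eqno{(0.3)}
$$
for every real character $\chi$ of modulus at most $\lambda$. The Moebius and Liouville functions
satisfy (0.3), by the Siegel-Walfisz theorem.

\begin{thm}
Fix $A\geq1$. Let $g$ satisfy {\rm(0.3)} and let $f$ be any Boolean function with
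$$
\Big|\sum_{1\leq x<X}g(x)f(x)\Big|\geq\frac X{(\log\lambda)^A}.\eqno{(0.4)}
$$
Then Majority on $\lfloor\lambda^{1/30}\rfloor$ bits has a circuit of depth $O_A(1)$ and size
$\lambda^{O_A(1)}$ made of AND, OR, NOT gates and a single layer of $f$-gates.
\end{thm}

\begin{cor}
For each integer $r\geq2$ the following are equivalent.

{\rm(i)} No family of $AC^0[r]$ circuits of bounded depth and polynomial size computes Majority
for infinitely many input lengths.

{\rm(ii)} For every $f$ computed by such a family, $\sum_{x<X}g(x)f(x)=o(X)$, uniformly over the
multiplicative $g:\mathbb N\to[-1,1]$ satisfying {\rm(0.3)}.
\end{cor}

The closest earlier result is due to Allender, Saks and Shparlinski [A-S-S], who reduced Majority
to the exact recognition of primes and of squarefree integers. That is a worst case statement and
does not involve the sign of $\mu$. As a by-product, Theorem 2 and the lower bounds of Razborov
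and Smolensky [R], [S] give the conjectures on $AC^0[\ell]$ and on polynomials of polylogarithmic
degree recorded in [K-K-V, \S1.2].

As in the criterion of K\'atai [K] and Bourgain-Sarnak-Ziegler [B-S-Z], both proofs lead to the
correlations
$$
C(x_1,x_2)=\sum_{y\in\Z}f(py+x_1)f(qy+x_2).\eqno{(0.5)}
$$
Before applying Cauchy's inequality, we group the primes so that $p/q$ is a power of $2$ modulo
many numbers $2^v-1$. Multiplication by $p/q$ then translates certain periodic digit patterns.
We arrange that these patterns are disjoint on the $p$-side and meet in exactly one place on the
$q$-side. Adding some of them, with the common place left out, is easy for a circuit, and it
shifts $x_2$ in proportion to the \emph{number} of patterns used. So if $f$ cannot count, (0.5)
is nearly invariant under these shifts. The construction is given in \S1.

For the strong savings required in Theorem 1 we use the recent correlation bound of Chattopadhyay,
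Hatami, Lee, Lovett, Tal and Viola [CHLLTV]. The other main inputs are theorems of Gallagher [Ga],
Srinivasan [Sr] and Klurman-Mangerel-Ter\"av\"ainen [K-M-T]. Each is stated where it is used.

\bigskip
\noindent{\bf 1. Periodic digit patterns and Hamming weights}

Let $m$ be a large integer, $M=m^{12}$, and $t=2^\tau$ with $\tau\geq1$ an integer. Choose
distinct primes $v_1,\dots,v_{4m}\in[m^8,2m^8]$ and put
$$
a_j=t^{v_j}-1,\qquad a=\mathrm{lcm}(a_1,\dots,a_{4m})\leq t^{8m^9}.
$$
Choose integers $1\leq\sigma_j<m^8$ so that the sets
$$
\{\pm\sigma_j+iv_j:\ |i|\leq9m^3\}\qquad(1\leq j\leq4m)\eqno{(1.1)}
$$
are pairwise disjoint. This can be done successively: the earlier sets have at most $160m^4$
elements in all, and each element excludes at most $40m^3$ values of $\sigma_j$.

Call positive integers $p,q\leq t^{m^{10}}$ \emph{coupled} if they are coprime to $a$ and, for at
least $m$ indices $j$,
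$$
p\equiv t^{\pm\sigma_j}q\pmod{a_j},\eqno{(1.2)}
$$
with a sign that may depend on $j$. A \emph{projection} is a nonnegative integer function of
$\ve\in\{0,1\}^m$ each of whose binary digits is either $0$ or one of the variables $\ve_j$.
Write $|\ve|=\sum\ve_j$.

\begin{lemma}
Let $p,q$ be coupled and let $w=h2^ut^M$, with integers $1\leq h<t$, $u\geq0$. There are integer
functions $z\geq0$, $Y_1$, $Y_2$ on $\{0,1\}^m$ such that
$$
pz(\ve)=Y_1(\ve),\qquad qz(\ve)=Y_2(\ve)+|\ve|w.\eqno{(1.3)}
$$
Each of $Y_1,Y_2$ is a signed sum of three projections. These projections and $Y_1$ are at most
$2^ut^{2M}$.
\end{lemma}

\begin{proof}
Multiplying by $2^u$ at the end, we may take $u=0$. Index the variables by $m$ values of $j$
satisfying (1.2). Let $L_j$ be the least multiple of $v_j$ with $L_j\geq2jm^{10}$. Then
$L_j\leq9m^{11}$, $L_j/v_j\leq9m^3$, and distinct $L_j$ differ by more than $m^{10}+1$. Set
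$$
G_j=\sum_{-L_j/v_j\leq i<L_j/v_j}t^{M+iv_j},\qquad\text{so that}\qquad
a_jG_j=t^{M+L_j}-t^{M-L_j}.
$$
Let $0<r_j<a_j$ be the inverse of $q$ modulo $a_j$. By (1.2), for some
$\sigma_j'\in\{\sigma_j,v_j-\sigma_j\}$,
$$
pr_j=t^{\sigma'_j}+a_jb_j,\qquad qr_j=1+a_jc_j,\qquad 0\leq b_j<p,\quad0\leq c_j<q.
$$
Hence $z_j=hr_jG_j$ satisfies
$$
\begin{aligned}
pz_j&=ht^{\sigma'_j}G_j+hb_jt^{M+L_j}-hb_jt^{M-L_j},\\
qz_j-w&=h(G_j-t^M)+hc_jt^{M+L_j}-hc_jt^{M-L_j}.
\end{aligned}\eqno{(1.4)}
$$
Fix one of the six terms on the right and let $j$ vary. We claim that the resulting numbers occupy
disjoint sets of base $t$ positions. For $ht^{\sigma_j'}G_j$ this follows from (1.1). For
$h(G_j-t^M)$, an equality $iv_j=i'v_{j'}$ with $j\neq j'$ forces $v_{j'}\mid i$, which is
impossible when $0<|i|\leq9m^3$. For the other four terms, use $hb_j,hc_j<t^{m^{10}+1}$ and the
spacing of the $L_j$.

Multiply (1.4) by $\ve_j$ and sum. Each of the six terms gives a projection, and (1.3) holds with
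$z=\sum\ve_jz_j$. The size bounds follow from $L_j\leq9m^{11}$.
\end{proof}

By a \emph{test} we mean a function
$$
\ve\mapsto f\big(n_1+Y_1(\ve)\big)\,f\big(n_2+Y_2(\ve)\big),
$$
where $n_1,n_2\in\Z$ and $Y_1,Y_2$ are signed sums of three projections bounded by $X$. It vanishes
identically unless $|n_1|,|n_2|\leq4X$. Addition, subtraction and comparison have bounded depth
circuits of polynomial size. So a test is computed by a circuit of depth $O(1)$ and size
$\lambda^{O(1)}$ with two parallel $f$-gates.

\begin{lemma}
In the setting of Lemma 1, assume $2^ut^{2M}\leq X$. For all $x_1,x_2\in\Z$, the function
$\ve\mapsto C(x_1,x_2-|\ve|w)$ is a sum of at most $3X/p$ tests.
\end{lemma}

\begin{proof}
Replace $y$ by $y+z(\ve)$ in (0.5). By (1.3),
$$
C(x_1,x_2-|\ve|w)=\sum_yf\big(py+x_1+Y_1(\ve)\big)f\big(qy+x_2+Y_2(\ve)\big).
$$
Since $0\leq Y_1\leq X$, only those $y$ with $-X\leq py+x_1<X$ contribute.
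\end{proof}

\bigskip
\noindent{\bf 2. Type-II sums}

Put $e(\theta)=e^{2\pi i\theta}$. For $\Phi(\theta)=\sum_nc_ne(n\theta)$ write
$$
\Vert\Phi\Vert_A=\sum_n|c_n|,\qquad\Phi[f](x)=\sum_nc_nf(x+n).
$$
We first reduce bilinear sums to coupled pairs. Here $f$ is still arbitrary.

\begin{lemma}
Let $P\geq t^{16m^9}$ and $2P\leq t^{m^{10}}\leq X$. Let $F=\Phi[f]$ be real valued, and suppose
that
$$
\Big|\sum_{y\in\Z}F(py)F(qy)\Big|\leq\eta\frac XP
$$
for all coupled primes $p,q\sim P$. Then for any $\alpha_p\in[-1,1]$
$$
\sum_{1\leq y\leq X/P}\Big|\sum_{p\sim P}\alpha_pF(py)\Big|
\ll\frac X{\log P}\big(\eta^{1/2}+e^{-m/4}\Vert\Phi\Vert_A\big).\eqno{(2.1)}
$$
\end{lemma}

\begin{proof}
For $\xi\in\{0,1\}^{4m}$ choose $B_\xi$ with $B_\xi\equiv t^{\xi_j\sigma_j}\pmod{a_j}$ for all $j$.
These congruences are compatible, since $(a_j,a_{j'})=t-1$ for $j\neq j'$. All $B_\xi$ and all
$p\sim P$ are units modulo $a$. Thus the left side of (2.1) is at most
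$$
\sum_{r\in(\Z/a\Z)^*}\ \sum_{y\leq X/P}
\Big|\E_\xi\sum_{\substack{p\sim P\\p\equiv rB_\xi\,(a)}}\alpha_pF(py)\Big|.
$$
Apply Cauchy's inequality and extend the sum over $y$ to $\Z$. The square of this expression is at
most
$$
\varphi(a)\frac XP\sum_r\E_{\xi,\xi'}
\sum_{\substack{p\equiv rB_\xi\,(a)\\q\equiv rB_{\xi'}\,(a)}}
\Big|\sum_{y\in\Z}F(py)F(qy)\Big|.
$$
Since $a\leq P^{1/2}$, each class contains $O(P/(\varphi(a)\log P))$ of our primes, by
Brun-Titchmarsh. If $\xi,\xi'$ differ in at least $m$ places, then $p,q$ are coupled. The other
pairs $\xi,\xi'$ have probability at most $e^{-m/2}$ by Hoeffding's inequality, and for them the
inner sum is $O(\Vert\Phi\Vert_A^2X/P)$. This gives (2.1).
\end{proof}

From here to the end of \S3, $f$ is as in Theorem 1 and $s$ is an integer. We use two results
on polynomials.

\smallskip
(a) ([R], [S]) For an $AC^0[\ell]$ circuit of size $S$ and depth $\Delta'$, and $0<\eta<1/2$, there
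is a random $\{0,1\}$-valued polynomial over $\mathbb F_\ell$ of degree
$O_\ell(\log(S/\eta))^{\Delta'}$ that agrees with the circuit at each input with probability at
least $1-\eta$.

(b) ([CHLLTV], Theorem 1) Let $L$ be odd and let $\mathcal M$ be the sum modulo $2$ of $n$
majorities on disjoint blocks of $L$ bits. A $\{0,1\}$-valued polynomial $\Pi$ of degree at most
$D$, over any field, satisfies $|\E(-1)^{\mathcal M+\Pi}|\leq(4D/\sqrt L)^n$.
\smallskip

The circuits to which we apply (a) have size $2^{O(s)}$ and depth $\Delta+O(1)$. Fix an integer
$C_1$ so that $D=s^{C_1}$ bounds their degree when $\eta=2^{-s^3}$. Put
$$
R=4sD+1,\qquad m=s^2R^2,\qquad\nu=\lfloor\lambda/s^2\rfloor,\qquad U=\lambda-2\nu.\eqno{(2.2)}
$$
We may assume $m^{40}\leq\lambda$. Otherwise (0.1) is trivial and, for $C$ large, the range in
(0.2) is empty.

The Fourier multiplier attached to one majority is
$$
K(\theta)=\E_{\ve\in\{0,1\}^{R^2}}\ \mathrm{sgn}\big(|\ve|-R^2/2\big)\,e(-|\ve|\theta).
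$$
With $T=|\ve|-R^2/2$, symmetry gives $|K(\theta)|=|\E\sin(2\pi|T|\theta)|$. We have
$\E|T|\geq R/3$ and $\E|T|^3\leq R^3$. Since $\sin x\geq x-x^3/6$ for $x\geq0$,
$$
|K(\theta)|\geq R\Vert\theta\Vert\qquad\text{for }\Vert\theta\Vert\leq\frac1{10R}.\eqno{(2.3)}
$$

Fix a smooth even function $\phi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Define the
$1$-periodic function
$$
\psi_u(\theta)=\sum_{r\leq20R}\ \sum_{\substack{b\in\Z\\(b,r)=1}}
\phi\big(2^u(\theta-b/r)\big).
$$
If a smooth function $\Psi$ on $\mathbb R/\Z$ is supported in an interval $I$, then
$$
\Vert\Psi\Vert_A\ll\Vert\Psi\Vert_\infty+|I|\,\Vert\Psi'\Vert_\infty.\eqno{(2.4)}
$$
To see this, split the Fourier series at frequency $1/|I|$ and use Cauchy's inequality and
Parseval's identity. In particular $\Vert\psi_U\Vert_A\ll R^2$.

\begin{lemma}
There is a finite decomposition
$$
1-\psi_U(\theta)=\sum_i\Psi_i(\theta)K(w_i\theta)^{s^2},\qquad
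\sum_i\Vert\Psi_i\Vert_A\ll\lambda R^5m\,80^{s^2},
$$
in which each $w_i$ has the form $r2^{u'}$ with $1\leq r\leq20R$ and $0\leq u'\leq U$.
\end{lemma}

\begin{proof}
We split $1-\psi_U$ into $O(\lambda R^5)$ smooth pieces $\phi_i$. Each will be supported in an
interval $I_i$ and satisfy $\phi_i\ll1$, $\phi_i'\ll1/|I_i|$. For each we find $w_i\ll1/|I_i|$ of the
required form with
$$
\frac1{80R}\leq\Vert w_i\theta\Vert\leq\frac1{10R}\quad\text{on the support of }\phi_i.
\eqno{(2.5)}
$$
Then put $\Psi_i(\theta)=\phi_i(\theta)K(w_i\theta)^{-s^2}$. By (2.3), (2.4) and
$|K'|\leq2\pi R^2$ we get $\Vert\Psi_i\Vert_A\ll m\,80^{s^2}$, as needed.

Let $u_0$ be least with $2^{u_0}\geq10(20R)^2$. For $u\geq u_0$ the terms of $\psi_u$ have disjoint
supports. Write
$$
1-\psi_U=(1-\psi_{u_0})+\sum_{u_0\leq u<U}(\psi_u-\psi_{u+1}).
$$
The function $\psi_u-\psi_{u+1}$ consists of $O(R^2)$ pieces, supported where
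$2^{-u-1}\leq|\theta-b/r|\leq2^{1-u}$. For such a piece choose $w_i=r2^{u'}$, $0\leq u'\leq u$, with
$1/(40R)<w_i2^{-u}\leq1/(20R)$. This gives (2.5).

Split $1-\psi_{u_0}$ by a smooth partition of unity into $O(R^5)$ pieces supported in intervals of
length $R^{-5}$. Take a point $\theta_0$ where a given piece is nonzero. By Dirichlet's theorem,
$\Vert r\theta_0\Vert\leq1/(20R)$ for some $r\leq20R$. Also $\Vert r\theta_0\Vert\geq2^{-u_0}$,
because $\psi_{u_0}(\theta_0)\neq1$. Hence some $w_i=r2^{u'}$ with $0\leq u'\leq u_0$ satisfies
$1/(40R)<\Vert w_i\theta_0\Vert\leq1/(20R)$. As $w_i\ll R^3$, (2.5) holds on the whole piece.
\end{proof}

Now decompose
$$
f=f_1+F,\qquad F=\Phi[f],\qquad\Phi(\theta)=1-\psi_U(2^\nu\theta).\eqno{(2.6)}
$$
Both parts are real, since $\psi_U$ is real and even.

\begin{lemma}
If $m^{11}\leq\log_2P\leq\lambda/m^4$ and $\alpha_p\in[-1,1]$, then
$$
\sum_{1\leq y\leq X/P}\Big|\sum_{p\sim P}\alpha_pF(py)\Big|\ll2^{-s^2}X.\eqno{(2.7)}
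$$
\end{lemma}

\begin{proof}
Apply \S1 with $\tau=\lfloor(\log_2P)/(16m^9)\rfloor$. Then $t>20R$, $\tau M\leq\nu$, and $P$ lies in
the range of Lemma 3. Fix coupled primes $p,q\sim P$ and consider the seminorm
$$
N(\Psi)=\frac PX\sup_{x_1,x_2}\Big|\sum_yf(py+x_1)\,\Psi[f](qy+x_2)\Big|.
$$
It satisfies $N(\Psi_1\Psi_2)\leq\Vert\Psi_1\Vert_AN(\Psi_2)$.

Let $w=2^\nu w_i$, with $w_i=r2^{u'}$ from Lemma 4. Then $w=r2^ut^M$ with $u=u'+\nu-\tau M\geq0$, and
$2^ut^{2M}\leq2^{U+2\nu}=X$. So Lemma 2 applies. Divide the $m$ variables into $s^2$ blocks of
length $R^2$, and let $\mathcal M$ be as in (b). For $\Psi(\theta)=K(w\theta)^{s^2}$ we have
$$
\sum_yf(py+x_1)\Psi[f](qy+x_2)=\pm\,\E_\ve(-1)^{\mathcal M(\ve)}C(x_1,x_2-|\ve|w).
$$
By (a), (b) and $\E(-1)^{\mathcal M}=0$, the mean of $(-1)^{\mathcal M}$ times a test is
$O(s^{-s^2}+2^{-s^3})$. Lemma 2 therefore gives $N(\Psi)\ll s^{-s^2}$.

Replace $\theta$ by $2^\nu\theta$ in Lemma 4, which leaves the norms $\Vert\cdot\Vert_A$ unchanged.
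Since $s\geq\log_2\lambda$ is large,
$$
N(\Phi)\ll\lambda R^5m(80/s)^{s^2}\ll2^{-3s^2}.
$$
Expanding $F(py)$ into translates of $f$, we obtain
$$
\Big|\sum_yF(py)F(qy)\Big|\leq\Vert\Phi\Vert_AN(\Phi)\frac XP\ll2^{-2s^2}\frac XP.
$$
Lemma 3 completes the proof.
\end{proof}

\bigskip
\noindent{\bf 3. Type-I sums and conclusion of Theorem 1}

Let $\Lambda'(n)=\log n$ for $n$ prime, and $\Lambda'(n)=0$ otherwise. Let $W\leq2^{40R}$ be the
product of the primes up to $20R$, and put $\Lambda_W(n)=\frac W{\varphi(W)}1_{(n,W)=1}$. We first
dispose of $f_1$.

\begin{lemma}
For $1\leq d\leq2^\nu$, $2^{-\nu}X\leq Y\leq X$ and every fixed $B$,
$$
\sum_{n\leq Y}(\Lambda'-\Lambda_W)(n)f_1(dn)\ll_BY\lambda^{-B}.\eqno{(3.1)}
$$
\end{lemma}

\begin{proof}
By (2.6), $f_1$ is a sum of $O(R^2)$ functions
$$
f_{b/r}(x)=\sum_{n\in\Z}2^{-U}\widehat\phi(2^{-U}n)\,e(-nb/r)\,f(x+2^\nu n).
$$
Each is $O(1)$, and shifting the summation shows that
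$$
f_{b/r}(x+2^\nu rh)-f_{b/r}(x)\ll r|h|2^{-U}\qquad(h\in\Z).
$$
Put $Q=2^\nu r$ and $H=2^{-4\nu}X$. Discard $n\leq2^{-3\nu}X$, divide the remaining range into
intervals $(y,y+H]$, and discard the last incomplete one. The discarded terms are negligible. On a
residue class modulo $Q$ inside one interval, $f_{b/r}(dn)$ varies by $O(2^{-2\nu})$. Both $\Lambda'$
and $\Lambda_W$ vanish on the non-reduced classes. So it suffices to show that on each reduced
class both have sum
$$
\frac H{\varphi(Q)}\big(1+O_B(\lambda^{-B})\big).\eqno{(3.2)}
$$
For $\Lambda_W$ this follows from periodicity, since every prime factor of $Q$ divides $W$.

For $\Lambda'$ we use Gallagher's theorem ([Ga], Theorem 7). There are constants $c,c'>0$ such that,
for $\exp\sqrt{\log y}\leq T\leq y^c$ and $y/T\leq H\leq y$,
$$
\sum_\chi\Big|\sum_{y<n\leq y+H}\big(\Lambda'(n)\chi(n)-\delta_\chi(n)\big)\Big|
\ll H\exp\Big(-c'\frac{\log y}{\log T}\Big).
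$$
Here $\chi$ runs over the primitive characters of conductor at most $T$. The function
$\delta_\chi(n)$ is $1$ for the trivial character, $-n^{\beta-1}$ for the possible real character
with an exceptional zero $\beta$, and $0$ otherwise. Take $T=2^{4\nu}$, so that
$\log y/\log T\gg s^2\gg(\log\lambda)^2$. A real primitive character whose conductor divides $Q$
has conductor at most $8r\leq\lambda$. For such a character Siegel's theorem gives
$1-\beta\gg\lambda^{-1/2}$, so $n^{\beta-1}\ll_B\lambda^{-B}$. Orthogonality of characters now gives
(3.2).
\end{proof}

For the type-I sums we use Srinivasan's robust form of Heged\H us's lemma ([Sr], \S3.1), in the
following special case.

\smallskip
(c) Let $\kappa$ be a large power of $\ell$ and $n=\lfloor\kappa^2/100\rfloor$. Suppose that a
polynomial over $\mathbb F_\ell$ is nonzero on at most an $e^{-400}$ fraction of the points of
$\{0,1\}^n$ of weight $\lfloor n/2\rfloor-\kappa$, and on at least half of those of weight
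$\lfloor n/2\rfloor$. Then its degree is at least $\kappa/25$.

\begin{lemma}
If $(d,2\ell)=1$ and $\log_2d\leq\lambda/(2m^3)$, then
$$
\sum_{n\geq1}\Lambda_W(n)f(dn)=\frac Xd\big(\rho+O(1/s)\big).\eqno{(3.3)}
$$
\end{lemma}

\begin{proof}
Put $f^\circ(x)=f(x)1_{(x,2\ell)=1}$. This function has an $AC^0[\ell]$ circuit of size $2^{O(s)}$
and depth $\Delta+O(1)$. Let $W'$ be the part of $W$ coprime to $2\ell$, let $Q=dW'$, and set
$$
S(b)=\sum_{x\equiv b\,(Q)}f^\circ(x).
$$
The left side of (3.3) is $W/\varphi(W)$ times the sum of $S(b)$ over $\varphi(W')$ classes. So it
suffices to show that any two values of $S$ differ by at most $X/(sQ)$.

Suppose that two values differ by more. Take a power $\kappa$ of $\ell$ with
$25s^3D<\kappa\leq25\ell s^3D$, and let $n\leq m^2$ be as in (c). Since $(\kappa,Q)=1$, we can write the
two classes as $b+ib'$ with $i=\lfloor n/2\rfloor-\kappa$ and $i=\lfloor n/2\rfloor$.

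Let $J=\lceil\log_2Q\rceil$, so that $nJ\leq\lambda$. Since $Q$ is odd, for each $0\leq j<n$ there is
$0\leq c_j<Q$ with $2^{jJ}c_j\equiv b'\pmod Q$. Then $Y(\ve)=\sum\ve_j2^{jJ}c_j$ is a projection, less
than $X$, and
$$
S(b+|\ve|b')=\sum_{\substack{-X\leq x<X\\x\equiv b\,(Q)}}f^\circ\big(x+Y(\ve)\big).
$$
The probability that a random summand equals $1$ thus depends only on $|\ve|$, and it differs by at
least $1/(3s)$ between our two weights. A threshold of $O(s^2)$ independent random summands
distinguishes these weights, with error probability at most $e^{-500}$ at each such input.

Represent the threshold exactly by a polynomial of degree $O(s^2)$, and apply (a) to each summand.
For a suitable choice of the randomness we obtain a polynomial of degree at most $s^3D$ that
satisfies the hypotheses of (c). This contradicts $\kappa>25s^3D$.
\end{proof}

To prove (0.2), let $P$ be as in Lemma 5. Since $f(pn)=0$ for $p\sim P$ and $n>X/P$, the
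decomposition (2.6) and Lemmas 5 and 6 give
$$
\sum_{p\sim P}\alpha_p\sum_{n\geq1}(\Lambda'-\Lambda_W)(n)f(pn)\ll_BX\lambda^{-B}
$$
for arbitrary signs $\alpha_p$. Together with Lemma 7, this yields (0.2).

For (0.1), let $\mathcal P$ be the set of primes in
$\big(2^{m^{11}},2^{\lfloor\lambda/m^4\rfloor}\big]$. Write $d=p_1\cdots p_{k-1}$ and consider
$$
\Sigma=\sum_{p_1,\dots,p_{k-1}\in\mathcal P}\ \sum_{n<X/d}\Lambda'(n)\big(f(dn)-\rho\big).
$$
We replace $\Lambda'(n)f(dn)$ by $\Lambda_W(n)f(dn)$. To estimate the error, restrict $p_1$ to one of
at most $\lambda$ dyadic ranges $p_1\sim P$, and sum over $y=p_2\cdots p_{k-1}n\leq X/P$. The total
coefficient of a given $y$ is $O(\lambda^{k-1})$, so Lemma 5 handles the contribution of $F$.
Lemma 6, applied for each fixed $d$, handles that of $f_1$. The total error is
$O_B(X\lambda^{-B})$. By Lemma 7 and the prime number theorem,
$$
\Sigma\ll\frac Xs(\log\lambda)^{k-1}.\eqno{(3.4)}
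$$

Call $x\in E_k$ regular if its $k-1$ smallest prime factors lie in $\mathcal P$. In $\Sigma$, the
terms with a repeated $p_i$ or with $n<X^{1-1/m}$ contribute $O(X(\log\lambda)^{k-1}/m)$. In the other
terms $n$ is the largest prime factor of $dn$, and $\log n=(1+O(1/m))\log X$. Dividing (3.4) by
$(k-1)!\log X$, we find
$$
\sum_{x\text{ regular}}\big(f(x)-\rho\big)\ll\frac X{s\lambda}(\log\lambda)^{k-1}.
$$
Finally, write any other $x\in E_k$ with $x>X^{1/2}$ as $dq$, where $q\geq X^{1/(2k)}$ is its largest
prime factor. For given $d$ there are $O(X/(d\lambda))$ choices of $q$. By Mertens' theorem,
$\sum_{p<X,\,p\notin\mathcal P}1/p\ll\log s$. Hence the number of irregular $x$ is
$$
\ll\frac X\lambda(\log\lambda)^{k-2}\log s.
$$
Since $|E_k|\asymp X(\log\lambda)^{k-1}/\lambda$ and $s\geq\log_2\lambda$, Theorem 1 follows.

\bigskip
\noindent{\bf 4. Computing Majority}

Now $f$ is arbitrary. We apply \S1 with
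$$
m=\lfloor\lambda^{1/30}\rfloor,\qquad\tau=\lfloor\lambda^{1/10}\rfloor,
$$
so that $t^M\leq2^{\sqrt\lambda}$. Put $H=\lfloor t^{1/2}\rfloor$ and
$\kappa=\lceil\log_2\lambda\rceil$. Let $\E_h$ denote the average over $1\leq h\leq H$, and set $g(n)=0$
for $n\leq0$.

We use the following case of [K-M-T], Theorem 1.5 and Corollary 1.6.

\smallskip
(d) Let $H\geq10$, $Y\geq Hq$, $(\log H)^{-1/200}\leq\eta\leq1$ and $q\leq Y^{\eta^{200}}$. Suppose that
the integer $q$ has at most $\pi(H^{\eta^2})/100$ distinct prime factors. For multiplicative
$g:\mathbb N\to[-1,1]$,
$$
\int_Y^{2Y}\sum_{b\in(\Z/q\Z)^*}
\Big|\sum_{\substack{y<n\leq y+Hq\\n\equiv b\,(q)}}g(n)-\Gamma_b\Big|^2dy\ll\eta\,\varphi(q)YH^2.
$$
Here either all $\Gamma_b$ are zero, or
$\Gamma_b=\frac{\chi(b)Hq}{3Y\varphi(q)}\sum_{n\leq3Y}g(n)\chi(n)$ for a real character $\chi$
modulo $q$.

\begin{lemma}
Let $g$ satisfy {\rm(0.3)}, let $1\leq j\leq m$, and put $Q=j^\kappa t^M$. Then
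$$
\sum_{0\leq x<X}\big|\E_hg(x-hQ)\big|\ll X\lambda^{-1/6000}.\eqno{(4.1)}
$$
\end{lemma}

\begin{proof}
Discard the $O(X/\lambda)$ integers $x$ divisible by the $\kappa$-th power of a prime. For the others
write $u=(x,Q)$, $x=ux'$ and $Q=uq$. Every prime factor of $Q$ occurs to a power at least $\kappa$, so
$q$ and $Q$ have the same prime factors. Since $(x',q)=1$, it follows that
$g(x-hQ)=g(u)g(x'-hq)$.

Apply (d) with $\eta=\lambda^{-1/3000}$ and $X^{1/2}\leq Y\leq X$. A real character modulo $q$ is also
a character modulo $8j\leq\lambda$, so (0.3) gives $\Gamma_b\ll H(\log\lambda)/\lambda$. Each progression
$\{x'-hq:1\leq h\leq H\}$ occurs in (d) for an interval of $y$ of length $q$. By Cauchy's inequality,
$$
\sum_{\substack{Y<x'\leq2Y\\(x',q)=1}}\big|\E_hg(x'-hq)\big|\ll\eta^{1/2}\frac{\varphi(Q)}QY+Hq,
$$
where the last term accounts for the endpoints. Sum over dyadic $Y\leq X/u$ and over $u\mid Q$, using
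$\sum_{u\mid Q}1/u\leq Q/\varphi(Q)$. The endpoints and the terms with $x'\leq2X^{1/2}$ contribute
$X^{1/2+o(1)}$.
\end{proof}

\begin{lemma}
Let $g$ satisfy {\rm(0.3)}, and suppose $|\sum_xg(x)f(x)|\geq\delta X$ with
$\delta\geq\lambda^{-1/10000}$. For any $0\leq i<i'\leq m$ there is a random test whose acceptance
probability depends only on $|\ve|$ and differs by $\gg(\delta/\log\lambda)^2$ between the weights $i$
and $i'$.
\end{lemma}

\begin{proof}
Take $j=i'-i$ in Lemma 8 and put $F(x)=f(x)-\E_hf(x+hQ)$. Then $|F|\leq1$, $F(x)=0$ for $x\geq X$,
and $|\sum_xg(x)F(x)|\geq\delta X/2$.

Let $\mathcal P$ be the set of primes in $(t^{16m^9},t^{m^{10}}]$, and let $\omega(y)$ count the primes
of $\mathcal P$ dividing $y$. Ramar\'e's identity
$$
g(x)=\sum_{\substack{x=py\\p\in\mathcal P}}\frac{g(p)g(y)}{1+\omega(y)}
$$
holds unless $\omega(x)=0$ or $p^2\mid x$ for some $p\in\mathcal P$. By the upper bound sieve there
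are $O(X/m)$ exceptions below $X$, and both sides are always bounded by $1$. Splitting $\mathcal P$
dyadically, we get
$$
\delta X\ll\sum_P\sum_{y\leq X/P}\Big|\sum_{p\sim P}g(p)F(py)\Big|.
$$
Since $\sum_P1/\log P\ll\log\lambda$, Lemma 3 provides coupled primes $p,q$ with
$$
\Big|\sum_yF(py)F(qy)\Big|\gg\Big(\frac\delta{\log\lambda}\Big)^2\frac Xp.
$$
The sum on the left equals
$$
\E_h\big[C(0,0)-C(0,hQ)\big]-\E_{h,h'}\big[C(h'Q,0)-C(h'Q,hQ)\big].
$$
Hence for some $x_1$ and some $h\leq H$
$$
|C(x_1,0)-C(x_1,hQ)|\gg\Big(\frac\delta{\log\lambda}\Big)^2\frac Xp.\eqno{(4.2)}
$$
Now $hQ=jw$, where $w=hj^{\kappa-1}t^M$ and $hj^{\kappa-1}<t$. The function $C(x_1,i'w-|\ve|w)$ takes
the two values in (4.2) at the weights $i'$ and $i$. By Lemma 2 it is a sum of at most $3X/p$ tests.
Choose one of them uniformly at random.
\end{proof}

We can now prove Theorem 2. Under (0.4), the gap in Lemma 9 is at least
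$\gamma=(\log\lambda)^{-2A-3}$. For each pair $i<i'$ take $n=\lceil100m/\gamma^2\rceil$ independent
copies of the random test. By Hoeffding's inequality they can be fixed so that, for all $2^m$
inputs, the fraction of accepting tests is within $\gamma/4$ of its expectation.

By approximate counting ([A], [A-B]), strings of length $n$ with at most $\alpha n$ ones can be
separated from those with at least $(\alpha+(\log n)^{-B})n$ ones by an AND, OR, NOT circuit of depth
$O_B(1)$ and size $n^{O_B(1)}$. Since $\log n\asymp\log\lambda$, we obtain a circuit $D_{i,i'}$ of the
required kind that rejects every input of weight $i$ and accepts every input of weight $i'$. Then
$$
\bigvee_{i'>m/2}\ \bigwedge_{i\leq m/2}D_{i,i'}
$$
computes Majority, which proves Theorem 2.

In the Corollary, (i) implies (ii) by substituting the circuit for $f$ in Theorem 2. Conversely,
suppose that (i) fails. Let $g$ be the Legendre symbol modulo a prime in $(\lambda,2\lambda]$. It
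satisfies (0.3), because each $g\chi$ is a nonprincipal character of modulus at most $2\lambda^2$.
The function $f=1_{[g=1]}$ depends only on a sum of the digits with weights at most $2\lambda$. So it
has a bounded depth circuit of polynomial size with majority gates of fan-in $O(\lambda^2)$. Take
$\lambda=\lfloor n^{1/3}\rfloor$, where $n$ runs over the lengths at which Majority has small
$AC^0[r]$ circuits. By padding, $f$ has such circuits for these $\lambda$, while
$\sum_{x<X}g(x)f(x)\sim X/2$. Thus (ii) fails.

\bigskip
\noindent{\bf References}

\begin{list}{}{\leftmargin=2.1cm\labelwidth=1.9cm}\small
\item[{[A]}] M.~Ajtai, \emph{$\Sigma^1_1$-formulae on finite structures}, Ann. Pure Appl. Logic 24
(1983).
\item[{[A-B]}] M.~Ajtai, M.~Ben-Or, \emph{A theorem on probabilistic constant depth computations},
STOC 1984.
\item[{[A-S-S]}] E.~Allender, M.~Saks, I.~Shparlinski, \emph{A lower bound for primality},
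J. Comput. System Sci. 62 (2001).
\item[{[B]}] J.~Bourgain, \emph{Moebius-Walsh correlation bounds and an estimate of Mauduit and
Rivat}, arXiv:1109.2784.
\item[{[B-S-Z]}] J.~Bourgain, P.~Sarnak, T.~Ziegler, \emph{Disjointness of Moebius from horocycle
flows}, Dev. Math. 28, Springer, 2013.
\item[{[CHLLTV]}] E.~Chattopadhyay, P.~Hatami, C.~H.~Lee, S.~Lovett, A.~Tal, E.~Viola,
\emph{Exponential correlation bounds for polynomials}, arXiv:2609.28839 (version for arbitrary
fields).
\item[{[Ga]}] P.~X.~Gallagher, \emph{A large sieve density estimate near $\sigma=1$}, Invent. Math.
11 (1970).
\item[{[Gr]}] B.~Green, \emph{On (not) computing the M\"obius function using bounded depth
circuits}, arXiv:1103.4991.
\item[{[K]}] I.~K\'atai, \emph{A remark on a theorem of H.~Daboussi}, Acta Math. Hungar. 47 (1986).
\item[{[K-K-V]}] G.~Kalai, M.~Kumar, B.~L.~Volk, \emph{M\"obius-pseudorandomness for algebraic
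circuits}, arXiv:2611.21201.
\item[{[K-M-T]}] O.~Klurman, A.~P.~Mangerel, J.~Ter\"av\"ainen, \emph{Multiplicative functions in
short arithmetic progressions}, arXiv:1909.12280.
\item[{[M-R]}] C.~Mauduit, J.~Rivat, \emph{Sur un probl\`eme de Gelfond: la somme des chiffres des
nombres premiers}, Ann. of Math. 171 (2010).
\item[{[R]}] A.~Razborov, \emph{Lower bounds on the size of bounded depth circuits over a complete
basis with logical addition}, Math. Notes 41 (1987).
\item[{[S]}] R.~Smolensky, \emph{Algebraic methods in the theory of lower bounds for Boolean circuit
complexity}, STOC 1987.
\item[{[Sr]}] S.~Srinivasan, \emph{A robust version of Heged\H us's lemma, with applications},
TheoretiCS 2 (2023), arXiv:2202.04982.
\end{list}

\end{document}
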